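\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{nota}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Global regularity of Euler-Poisson equations with large data]
{On the global regularity of multi-dimensional\\ Euler-Poisson equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q35, 35Q55, 35B30.}
\keywords{Euler-Poisson equations, large data, global regularity, plasma oscillations, energy-critical Schr\"odinger equation.}

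\begin{abstract}
We study the undamped Euler-Poisson system with pressure and a constant background. In two dimensions we prove that every smooth, localized, radial initial velocity, however large, yields a global smooth solution once the Poisson forcing is strong enough. The same holds for irrotational data without symmetry in a neighborhood that does not shrink as the forcing grows. The mechanism is that the envelope of the plasma oscillations solves the defocusing energy-critical Schr\"odinger equation in $\R^4$. In any dimension $d\geq2$, global regularity follows from scattering for a cubic Schr\"odinger equation in $\R^{d+2}$. This covers all radial data when $d=4$, and data of arbitrarily large amplitude when $d=3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Smooth solutions of the compressible Euler equations typically have a finite life span. In two and three dimensions this is so even for small, compactly supported disturbances of a constant state \cite{Si85,Al93}.

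A repulsive Poisson forcing can change this. In one dimension, Engelberg, Liu and Tadmor \cite{ELT01} found the critical threshold below which pressure-less flows stay smooth. Tadmor and Wei \cite{TW08} showed that, in the absence of a background charge, a large sub-critical set survives when a $\gamma$-law pressure is added. Their condition compares the slopes of the Riemann invariants with $\sqrt{k\rho_0}$, where $k$ is the strength of the forcing. In particular, data of any size whose slopes are $O(\sqrt{\rho_0})$ are globally regular when $k$ is large.

We are concerned here with the multi-dimensional system for an electron gas in a fixed ion background,
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\
u_t+u\cdot\nabla u+\rho^{-1}\nabla p(\rho)=-k\nabla\varphi,\qquad x\in\R^d,\quad d\geq2,\quad k>0,\\
-\Delta\varphi=\rho-1.
\end{array}\right.
\end{equation}
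The pressure is any smooth function with $p'>0$, for instance $A\rho^\gamma$ with $\gamma\geq1$. After a dilation of $x$ we may assume $p'(1)=1$. We normalize the electric field as
\[
E:=-\sqrt k\,\nabla\varphi,\qquad\text{so that}\qquad \rho=1+k^{-1/2}\dv E .
\]
The kinetic and electric energies are then $\frac12\int\rho|u|^2$ and $\frac12\int|E|^2$. We prescribe curl-free data $(u_0,E_0)$. The choice $E_0=0$ corresponds to $\rho_0\equiv1$.

The global theory of smooth solutions of \eqref{EP} is, to our knowledge, a theory of small data. Small irrotational perturbations of the equilibrium were treated by Guo \cite{Gu98} for $d=3$ (see also \cite{GMP13}). For $d=2$ they were treated by Jang \cite{Ja12} under radial symmetry, and by Ionescu and Pausader \cite{IP13} and Li and Wu \cite{LW14} in general; see \cite{GHZ17} for $d=1$. Large data can break down \cite{GT99}. Large global solutions are known for related systems, in which the gas is strongly damped \cite{CJ26,PSX26}, or has small density and expands into vacuum \cite{HJ19,BDDN21}. The limit $k\to\infty$ is the quasi-neutral limit, whose oscillations have been analyzed on bounded time intervals, e.g., in \cite{Gr96}. Multi-dimensional critical thresholds such as those of \cite{WTB12} concern pressure-less radial flows.

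Does strong Poisson forcing regularize large data in \eqref{EP}, as it does in \cite{TW08}? The pressure-less theory suggests that it does not. Radial oscillations of a cold plasma have an amplitude-dependent frequency, so neighboring particles drift out of phase and collide \cite{Da59}. For $d=2,3$ and every $k$, radial pressure-less solutions break down unless the data are exceptional \cite{Ro23,CS23}. Thus the pressure alone leads to breakdown, and so does the Poisson forcing alone.

We prove that the two together give global regularity. \emph{For $d=2$, every radial Schwartz pair $(u_0,E_0)$ yields a global smooth solution of \eqref{EP} for all sufficiently large $k$. So do the curl-free data in a neighborhood of this pair, and the neighborhood is independent of $k$.} This is theorem \ref{thm:two}.

The proof also describes the solution. For radial data write $E_0-iu_0=x\psi_0(|x|)$. Then, uniformly in space and time as $k\to\infty$,
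\[
(E-iu)(t,x)= e^{-i\sqrt k\,t}\,x\,\psi\big(t/\sqrt k,|x|\big)+o(1),
\]
where $\psi$ is the radial solution of
\begin{equation}\label{NLS}
i\psi_\tau+\tfrac12\Delta\psi=\kappa_d|\psi|^2\psi\quad\text{in }\R^{d+2},\qquad \psi(0)=\psi_0,\qquad
\kappa_d:=\frac{(d-1)(4-d)}{24}.
\end{equation}
The cubic term is the frequency shift of the cold plasma, and the Laplacian comes from the pressure. For $d=2$, \eqref{NLS} is the defocusing energy-critical equation in $\R^4$. All its finite energy solutions scatter, by the theorems of Bourgain \cite{Bo99} and of Ryckman and Visan \cite{RV07}. In every dimension we show that scattering for \eqref{NLS} implies global regularity for \eqref{EP} when $k$ is large (theorem \ref{thm:general}).

Although $\rho-1$ is of order $k^{-1/2}$, no rescaling brings these data within the range of \cite{Gu98,IP13,LW14}. If \eqref{EP} is scaled to $k=1$, the velocity becomes $u_0(x/\sqrt k)$. Its Mach number is arbitrary and its $L^2$ norm tends to infinity with $k$. For $d=2$ the norm $\|\nabla u_0\|_{L^2}$, which is unchanged by the scaling, is arbitrary as well.

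Several ingredients come from earlier work. The frequency shift goes back to Dawson \cite{Da59}, and formal envelope equations with such ``electronic nonlinearities'' are known in plasma physics \cite{Ku76}. We use Shatah's normal form \cite{Sh85} and a modified energy in the spirit of \cite{HITW15}. Energy estimates with quartic errors were obtained for \eqref{EP}, with $k$ fixed, by Zheng \cite{Zh19}. Large-data scattering for a Schr\"odinger equation was used to control a semilinear Klein-Gordon equation in \cite{KSV12}. Our main technical task is to prove energy, stability and decay estimates for the quasilinear system which are uniform in $k$.

The plan is the following. In section \ref{sec:env} we rewrite \eqref{EP} in terms of half-waves and derive \eqref{NLS}. Section \ref{sec:unif} contains the uniform estimates, which require no symmetry. The main theorems are stated and proved in section \ref{sec:global}. Section \ref{sec:break} shows that the required forcing must grow with the size of the data.

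\section{Half-waves and their envelope}\label{sec:env}

\subsection{The equations in fast time}
Set $\eps:=k^{-1/2}\leq1$. In sections \ref{sec:env} and \ref{sec:unif}, and in the proof of theorem \ref{thm:general}, $t$ denotes the fast time, which is $\sqrt k$ times the original one. We put
\[
\tau:=\eps^2t,\qquad w:=\eps u,\qquad e:=\eps E,\qquad n:=\rho-1=\dv e .
\]
Let $Q:=\nabla\Delta^{-1}\dv$ be the projection on gradients, and let $h(\rho):=\int_1^\rho p'(\varrho)\,d\varrho/\varrho$. The flow stays irrotational, so $w$ and $e$ are gradients, and \eqref{EP} reads
\begin{equation}\label{fast}
e_t+w+Q(nw)=0,\qquad w_t+w\cdot\nabla w+\eps^2\nabla h(\rho)-e=0 .
\end{equation}

We use two other forms of this system. Let $c:=\sqrt{p'(\rho)}$, $\theta:=\int_1^\rho c(\varrho)\,d\varrho/\varrho$ and $y:=\eps\theta$. With $D_t:=\partial_t+w\cdot\nabla$ we have the symmetric form
\begin{equation}\label{sym}
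D_tw+\eps c\nabla y=e,\qquad D_ty+\eps c\dv w=0 .
\end{equation}
For fixed $\eps$ and $s>d/2+1$, the standard local theory \cite{Ma84,IP13} gives a unique solution with $(n,w,e)\in C_tH^s$. It can be continued, and keeps any additional Sobolev regularity, as long as this norm is bounded and $\rho$ stays in a compact subset of $(0,\infty)$.

Next, let $\Lambda:=(1-\eps^2\Delta)^{1/2}$ and $H(n):=h(1+n)-n=O(n^2)$. Since $e-\eps^2\nabla n=\Lambda^2e$, the half-wave
\[
f:=\Lambda e-iw
\]
satisfies
\begin{equation}\label{half}
(\partial_t+i\Lambda)f=\cN:=-\Lambda Q(nw)+i\nabla\big(\tfrac12|w|^2+\eps^2H(n)\big).
\end{equation}

\subsection{The envelope equation}
A \emph{radial pair} $(u_*,E_*)$ consists of two real vector fields with $E_*-iu_*=x\psi_0(|x|)$, where $\psi_0$ is an even Schwartz function. We regard $\psi_0$ as a radial function on $\R^{d+2}$. Then \eqref{NLS} has a unique maximal Schwartz solution $\psi$. We call the pair \emph{sub-critical} if $\psi$ exists for all $\tau\geq0$ and
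\begin{equation}\label{subcrit}
\psi\in L^{d+4}\big([0,\infty)\times\R^{d+2}\big).
\end{equation}
This is the usual scale-invariant scattering condition. The \emph{envelope} of the pair is the vector field $\Psi(\tau,x):=x\psi(\tau,|x|)$, $x\in\R^d$.

\begin{lemma}\label{lem:env}
The envelope of a sub-critical pair satisfies, for every $j$,
\[
\sup_{\tau\geq0}\Big(\|\Psi(\tau)\|_{H^j(\R^d)}+(1+\tau)^{2/3}\|\Psi(\tau)\|_{W^{j,6}(\R^d)}\Big)<\infty .
\]
\end{lemma}

\begin{proof}
We first work in $\R^{d+2}$. The diagonal Strichartz exponent is $\mu=2(d+4)/(d+2)$, and $1/\mu'=1/\mu+2/(d+4)$. Let $\Gamma$ be either $\nabla$ or
\[
x+i\tau\nabla=e^{i|x|^2/2\tau}(i\tau\nabla)e^{-i|x|^2/2\tau}=e^{i\tau\Delta/2}\,x\,e^{-i\tau\Delta/2}.
\]
Both commute with $i\partial_\tau+\frac12\Delta$. The Gagliardo-Nirenberg inequality, applied to $\psi$ or to $e^{-i|x|^2/2\tau}\psi$, gives
\[
\sum_{|\alpha|=j}\|\Gamma^\alpha(|\psi|^2\psi)\|_{L^{\mu'}}\leq C_j\|\psi\|_{L^{d+4}}^2\sum_{|\alpha|=j}\|\Gamma^\alpha\psi\|_{L^{\mu}} .
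\]
Divide $[0,\infty)$ into finitely many intervals on which the norm in \eqref{subcrit} is small. The Strichartz inequality on each of them shows that $\|\Gamma^\alpha\psi(\tau)\|_{L^2}$ is bounded. Hence the radial functions $g(\tau):=e^{-i\tau\Delta/2}\psi(\tau)$ form a bounded set of Schwartz functions.

Now $\Delta_{\R^d}\big(xg(|x|)\big)=x\big(g''+\frac{d+1}{|x|}g'\big)$. Therefore $\Psi(\tau)=e^{i\tau\Delta/2}\big(xg(\tau,|x|)\big)$ in $\R^d$, where the fields $xg$ are bounded in $\mathcal S(\R^d)$. The free Schr\"odinger group preserves $H^j$ and maps $L^{6/5}$ to $L^6$ with norm $O(\tau^{-d/3})$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:app}
Let $\Psi$ be the envelope of a sub-critical pair and let $T<\infty$. For small $\eps$ there are radial fields $\tilde w,\tilde e$, defined for $0\leq\tau\leq T$, which satisfy the first equation of \eqref{fast} exactly and the second with a right-hand side $\cR$, such that
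\[
\tilde f:=\Lambda\tilde e-i\tilde w=\eps e^{-it}\Psi(\tau)+O(\eps^2),\qquad \cR=O(\eps^4).
\]
The errors are bounded in every Schwartz seminorm, uniformly for $\tau\leq T$.
\end{lemma}

\begin{proof}
We use a Lagrangian radius $r$. Given a small function $q(t,r)$, even and Schwartz in $r$, place the particle $r$ at the distance $X:=r(1+dq)^{1/d}$ from the origin. Define the radial components of the two fields by
\begin{equation}\label{lagr}
\tilde w(t,X):=X_t=\frac{Xq_t}{1+dq},\qquad
\tilde e(t,X):=\frac{r^d-X^d}{dX^{d-1}}=-\frac{Xq}{1+dq}.
\end{equation}
Then
\[
\tilde\rho:=1+\dv\tilde e=\frac{r^{d-1}}{X^{d-1}X_r}=\frac1{1+dq+rq_r}.
\]
At fixed $X$ we have $r_t=-X_t/X_r$, so that $\tilde e_t=-\tilde\rho\tilde w$. This is the first equation of \eqref{fast}, because $Q$ is the identity on radial fields.

Put $\nu:=d-1$ and $\Delta_r:=\partial_r^2+\frac{d+1}r\partial_r$, the radial Laplacian of $\R^{d+2}$. Since $(1/\tilde\rho)_r=r\Delta_rq$,
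\[
X_{tt}=\frac{r^d}{X^{d-1}}\Big(q_{tt}-\frac{\nu q_t^2}{1+dq}\Big),\qquad
\partial_Xh(\tilde\rho)=-\frac{X^{d-1}}{r^{d-2}}\,\tilde\rho^2p'(\tilde\rho)\Delta_rq .
\]
Hence the radial component of $\cR$ is $X\mathcal L[q]/(1+dq)$, where
\[
\mathcal L[q]:=q_{tt}+q-\frac{\nu q_t^2}{1+dq}-\eps^2(1+dq)^{2-2/d}\tilde\rho^2p'(\tilde\rho)\Delta_rq .
\]

Let $Z:=-e^{-it}\psi(\tau,r)$ and take $q:=\eps q_1+\eps^2q_2+\eps^3q_3$ with
\[
q_1=\Re Z,\qquad q_2=\frac\nu2|Z|^2+\frac\nu6\Re Z^2,\qquad q_3=-\frac{\kappa_d}4\Re Z^3 .
\]
Expand $\mathcal L[q]$ in $\eps$, treating $t$ and $\tau$ as independent variables. The coefficients of $\eps$ and $\eps^2$ are $(\partial_t^2+1)q_1$ and $(\partial_t^2+1)q_2-\nu(\Im Z)^2$, and both vanish. The coefficient of $\eps^3$ is
\[
(\partial_t^2+1)q_3+2\partial_t\partial_\tau q_1-\Delta_rq_1-2\nu\,\partial_tq_1\partial_tq_2+\nu d\,q_1(\partial_tq_1)^2 .
\]
Here
\[
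\partial_tq_1\partial_tq_2=\frac\nu6\Re(|Z|^2Z-Z^3),\qquad q_1(\partial_tq_1)^2=\frac14\Re(|Z|^2Z-Z^3),
\]
and $\nu d/4-\nu^2/3=2\kappa_d$. The terms in $Z^3$ cancel against $(\partial_t^2+1)q_3=2\kappa_d\Re Z^3$. What remains is
\[
-2\Re\big(i\partial_\tau Z+\tfrac12\Delta_rZ-\kappa_d|Z|^2Z\big),
\]
which is zero by \eqref{NLS}. Thus $\mathcal L[q]=O(\eps^4)$.

Finally, the map $x\mapsto x(1+dq(t,|x|))^{1/d}$ and its inverse differ from the identity by $O(\eps)$ in $\mathcal S$. So $\cR=O(\eps^4)$, and \eqref{lagr} gives $\tilde e-i\tilde w=-\eps xZ+O(\eps^2)$. Since $(\Lambda-1)\tilde e=O(\eps^3)$, the lemma is proved.
\end{proof}

\section{Estimates which are uniform in the forcing}\label{sec:unif}

Our solutions have size $\eps$, and they disperse on the time scale $\eps^{-2}$. The usual energy estimate would therefore lose a factor $e^{C/\eps}$. We need growth rates which are quadratic in the amplitude, with constants independent of $\eps$.

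In this section the constants in $\lesssim$ depend only on $d$ and $p$. We write $\|\cdot\|$ for the $L^2$ norm and $\jb\xi=(1+|\xi|^2)^{1/2}$. The symbol $\Lambda(\xi)=\jb{\eps\xi}$ satisfies
\begin{equation}\label{symb}
|\partial^\alpha\Lambda(\xi)|\leq C_\alpha\Lambda(\xi)\jb\xi^{-|\alpha|},\qquad 1\leq\Lambda(\xi)\leq\jb\xi .
\end{equation}
Thus $\Lambda\in S^1$ and $\Lambda^{-1},\,\eps\Lambda^{-1}\nabla\in S^0$, uniformly in $\eps$, where $S^j=S^j_{1,0}$. We use two standard facts \cite{Ta91}. Operators with symbols in $S^0$ are bounded on $L^2$. The composition of two operators whose orders add up to one differs by an $L^2$-bounded operator from the operator whose symbol is the product of the two symbols. Both bounds involve only finitely many seminorms.

We fix an integer $\ell\geq d+4$, depending only on $d$, which is large enough for lemmas \ref{lem:three} and \ref{lem:lin} and for \eqref{disp} and \eqref{bil} below. We write $|a|_\ell:=\|a\|_{W^{\ell,\infty}}$ and set
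\begin{equation}\label{indices}
m:=8\ell,\qquad s:=12\ell,\qquad N:=s+d+2 .
\end{equation}

\subsection{Interactions of three waves}
For signs $\iota_0,\iota_1,\iota_2\in\{\pm1\}$ put
\[
\Phi(\xi,\zeta):=\iota_0\Lambda(\xi)+\iota_1\Lambda(\zeta)+\iota_2\Lambda(\xi+\zeta).
\]
We claim that
\begin{equation}\label{nonres}
|\Phi(\xi,\zeta)|\geq\frac1{2\Lambda(\xi)} .
\end{equation}
This is clear if the signs agree. Otherwise $\pm\Phi=\Lambda(\xi_1)+\Lambda(\xi_2)-\Lambda(\xi_1+\xi_2)$, where $\xi_1,\xi_2$ are two of the vectors $\xi,\zeta,-\xi-\zeta$. Since $\Lambda$ is $\eps$-Lipschitz, this quantity is at least $\Lambda(\xi_j)-\eps|\xi_j|\geq1/(2\Lambda(\xi_j))$ for $j=1,2$. That gives \eqref{nonres} unless both $\Lambda(\xi_j)$ exceed $\Lambda(\xi)$. In the latter case $\xi_1+\xi_2=-\xi$ and $|\Phi|\geq1$.

\begin{lemma}\label{lem:three}
Let $\eta=\eta(t)\leq1$. Suppose that $|w|_\ell+|c-1|_\ell\lesssim\eta$, that
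\begin{equation}\label{osc}
|a|_\ell\lesssim\eta,\qquad |(\partial_t+i\iota_0\Lambda)a|_\ell\lesssim\eta^2,
\end{equation}
and that $(D_t+i\iota_jc\Lambda)g_j=G_j$ for $j=1,2$. Then there is a function $M(t)$ with $|M|\lesssim\eta\|g_1\|\|g_2\|$ such that
\[
\Big|\int ag_1g_2\,dx-\frac{dM}{dt}\Big|\lesssim\eta^2\|g_1\|\|g_2\|+\eta\big(\|G_1\|\|g_2\|+\|g_1\|\|G_2\|\big).
\]
\end{lemma}

\begin{proof}
Call a function of $(\xi,\zeta)$ \emph{tame} if each derivative $\partial_\xi^\alpha\partial_\zeta^\beta$ of it is bounded by $C\jb\xi^{C}\jb\zeta^{-|\beta|}$, with $C=C(\alpha,\beta)$ independent of $\eps$. We first show that $1/\Phi$ and $(\iota_1+\iota_2)\Lambda(\zeta)/\Phi$ are tame.

If $\iota_1=-\iota_2$, write $\Lambda(\xi+\zeta)-\Lambda(\zeta)=\int_0^1\xi\cdot\nabla\Lambda(\zeta+\lambda\xi)\,d\lambda$. By \eqref{symb} and Peetre's inequality $\Phi$ is tame, and by \eqref{nonres} so is $1/\Phi$. If $\iota_1=\iota_2$, the same two inequalities show that $\Phi/\Lambda(\zeta)$ is tame. Its modulus is at least $1/2$ when $\Lambda(\zeta)\geq2\Lambda(\xi)$, and at least $1/(4\Lambda(\xi)^2)$ otherwise, by \eqref{nonres}. Hence $\Lambda(\zeta)/\Phi$ and $1/\Phi$ are tame.

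Let $T_a$ be the pseudodifferential operator with symbol
\[
\sigma_a(x,\zeta):=(2\pi)^{-d}\int e^{ix\cdot\xi}\frac{i\,\hat a(\xi)}{\Phi(\xi,\zeta)}\,d\xi .
\]
After division by a large power of $\jb\xi$, a tame function has an integrable inverse Fourier transform in $\xi$. Therefore any prescribed finite number of $S^0$ seminorms of $\sigma_a$ and of $(\iota_1+\iota_2)\sigma_a\Lambda(\zeta)$ are $\lesssim|a|_\ell$, provided $\ell$ is large.

Set $M:=\int(T_ag_1)g_2\,dx$. In $dM/dt$, the terms $-i\iota_j\Lambda$ of the three evolution equations multiply the symbol by $-i\Phi$, and so they produce $\int ag_1g_2\,dx$. The sources $G_j$ and $(\partial_t+i\iota_0\Lambda)a$ produce errors of the stated size. After integration by parts, the remaining terms are $\int(Sg_1)g_2\,dx$ with
\[
S=[w\cdot\nabla,T_a]+(\dv w)T_a-i\big(\iota_1T_a(c-1)\Lambda+\iota_2\Lambda(c-1)T_a\big).
\]
The first two operators have norm $\lesssim\eta^2$. Up to an operator of norm $\lesssim\eta^2$, the last bracket has the symbol $(c-1)(\iota_1+\iota_2)\sigma_a\Lambda(\zeta)$, which is $O(\eta^2)$ in $S^0$. So $S$ has norm $\lesssim\eta^2$ on $L^2$.
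\end{proof}

\subsection{Energy and stability}
We call a coefficient \emph{admissible} if it is a finite sum of functions satisfying \eqref{osc}, with either sign $\iota_0$, plus a function which is $O(\eta^2)$ in $L^\infty$. Both the derivatives of a solution and the difference of two solutions will satisfy a system of the form
\begin{equation}\label{lin}
\begin{aligned}
D_tv+\eps c\nabla z-b&=F_1, &\qquad b_t+v+Q(w\dv b)&=QF_3,\\
D_tz+\eps c\dv v&=F_2, &\qquad z-\eps\dv b&=F_4 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:lin}
Let $w$ be a gradient, let $|w|_\ell+|c-1|_\ell\lesssim\eta$, and let the entries of $\nabla w$ and $\nabla c$ be admissible. Let $U$ be a finite family of real triples $(v,z,b)$, with $v$ and $b$ gradients, each of which solves \eqref{lin} with
\[
(F_1,F_2,F_3)=\mathcal AU+G,\qquad \|F_4\|\lesssim\eta\|U\|,
\]
where $\mathcal A$ is a matrix of admissible coefficients. If $\sup\eta$ is small enough, independently of $\eps$, then
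\[
\|U(t)\|\lesssim\Big(\|U(0)\|+\int_0^t\|G\|\,dt'\Big)\exp\Big(C\int_0^t\eta^2\,dt'\Big).
\]
\end{lemma}

\begin{proof}
Since $b$ is a gradient,
\[
-\int(w\cdot b)\dv b\,dx=\int\big(\partial_iw_j\,b_ib_j-\tfrac12|b|^2\dv w\big)dx .
\]
Summing over the triples, we obtain
\begin{equation}\label{enid}
\begin{aligned}
\frac12\frac d{dt}\|U\|^2=\sum\int\Big(&\tfrac12\big(|v|^2+z^2-|b|^2\big)\dv w+\partial_iw_j\,b_ib_j+\eps z\,v\cdot\nabla c\\
&+v\cdot F_1+zF_2+b\cdot F_3\Big)dx .
\end{aligned}
\end{equation}
Up to $O(\|G\|\|U\|)$, the right side is a sum of integrals of an admissible coefficient times two components of $U$. To apply lemma \ref{lem:three}, we decompose these components into half-waves.

Write $\equiv$ for equality up to a term with $L^2$ norm $\lesssim\eta\|U\|+\|G\|$. For gradients $w$ and $b$,
\[
Q(w\dv b)=w\cdot\nabla b+b\cdot\nabla w+Q(b\dv w-2\,b\cdot\nabla w).
\]
Indeed, $w\cdot\nabla b+b\cdot\nabla w=\nabla(w\cdot b)$, so both sides are gradients, and they have the same divergence. Hence $D_tb\equiv-v$.

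Put $b^\sharp:=\Lambda^{-1}(b-\eps\nabla z)$, so that $\|b^\sharp\|\lesssim\|U\|$. Let $P$ denote any of the multipliers $1$, $\Lambda^{-1}$, $\eps\Lambda^{-1}\partial_j$. The operators $[P,w\cdot\nabla]$, $[P,c]\nabla$ and $[P,c]\Lambda$ have norm $\lesssim\eta$. Using $\nabla\dv v=\Delta v$, we find
\begin{align*}
D_tv&\equiv b-\eps c\nabla z\equiv c\Lambda b^\sharp,\\
D_tb^\sharp&\equiv\Lambda^{-1}\big(-v+\eps^2\nabla(c\dv v)\big)\equiv-c\Lambda v .
\end{align*}
Thus $g:=b^\sharp-iv$ satisfies
\[
(D_t+ic\Lambda)Pg\equiv0,\qquad (D_t-ic\Lambda)P\bar g\equiv0 .
\]
The constraint in \eqref{lin} gives $b^\sharp=\Lambda b-\eps\Lambda^{-1}\nabla F_4$. Consequently, up to errors $O(\eta\|U\|)$ in $L^2$,
\[
v=-\Im g,\qquad b=\Lambda^{-1}\Re g,\qquad z=\eps\Lambda^{-1}\dv\Re g .
\]

Insert these expressions in \eqref{enid} and apply lemma \ref{lem:three} to each term. We obtain a real function $M$ with $|M|\lesssim\eta\|U\|^2$ and
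\[
\frac d{dt}\big(\|U\|^2-M\big)\lesssim\eta^2\|U\|^2+\|G\|\|U\| .
\]
For small $\eta$, $\|U\|^2-M$ is comparable to $\|U\|^2$, and Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:energy}
There is $\eta_0>0$, independent of $\eps$, with the following property. Let $(w,e)$ be an $H^{s+1}$ solution of \eqref{fast} on $[0,t_*]$, with $\|f(t)\|_{W^{m,6}}\leq\eta(t)\leq\eta_0$. Then
\begin{equation}\label{energy}
\|f(t)\|_{H^s}\lesssim\|f(0)\|_{H^s}\exp\Big(C\int_0^t\eta^2\,dt'\Big).
\end{equation}
Suppose in addition that the smooth gradients $(\tilde w,\tilde e)$ solve \eqref{fast} with a right-hand side $\cR$ in the second equation, and that $\|\tilde f\|_{W^{m,6}}\leq\eta$ and $\|\cR\|_{W^{m,6}}\leq\eta^2$. Then
\begin{equation}\label{stab}
\|(f-\tilde f)(t)\|\lesssim\Big(\|(f-\tilde f)(0)\|+\int_0^t\|\cR\|\,dt'\Big)\exp\Big(C\int_0^t\eta^2\,dt'\Big).
\end{equation}
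\end{lemma}

\begin{proof}
The operators $Q$, $\Lambda^{-1}$ and $\Lambda(1-\Delta)^{-1/2}$ are bounded on $L^r$ for $1<r<\infty$, uniformly in $\eps$. So $\|\cN\|_{W^{m-2,6}}\lesssim\eta^2$. By \eqref{half}, Sobolev's inequality and \eqref{indices}, the derivatives of $w=-\Im f$ and $e=\Lambda^{-1}\Re f$ of order at most $s/2+2$ are admissible. The functions $\theta$ and $c-1$ are linear in $n$ up to quadratic terms, so their derivatives of order at most $s/2+1$ are admissible too. The same holds for the approximate solution. Below we regard $c$ and $n$ as smooth functions of $\theta$, and we let $c_1:=\frac{dc}{d\theta}(0)$.

For \eqref{energy}, let $U$ consist of the triples $\partial^\alpha(w,y,e)$ with $|\alpha|\leq s$. By \eqref{fast} and \eqref{sym}, they solve \eqref{lin} with
\begin{align*}
F_1&=-[\partial^\alpha,w\cdot\nabla]w-\eps[\partial^\alpha,c]\nabla y, & F_3&=w\,\partial^\alpha n-\partial^\alpha(nw),\\
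F_2&=-[\partial^\alpha,w\cdot\nabla]y-\eps[\partial^\alpha,c]\dv w, & F_4&=\eps\,\partial^\alpha(\theta-n).
\end{align*}
Each term of $F_1,F_2,F_3$ is a product of two derivatives of $w$, $y$, $e$ or $\eps(c-1)$. Their orders are at most $s$, and add up to at most $s+1$. The factor of lower order is admissible. The other factor is a component of $U$ or, by the chain rule, is
\[
\eps\,\partial^\beta(c-1)=c_1\partial^\beta y+O(\eta|U|).
\]
So the hypothesis on $F_1,F_2,F_3$ holds with $G=0$. Since $\theta-n=O(\theta^2)$, the chain rule also gives $|F_4|\lesssim\eta|U|$. In particular $\|U\|^2$ is comparable to $\|(w,\eps n,e)\|_{H^s}^2=\|f\|_{H^s}^2$, and lemma \ref{lem:lin} yields \eqref{energy}.

For \eqref{stab}, take the single triple $U=(v,z,b)=(w-\tilde w,y-\tilde y,e-\tilde e)$. It solves \eqref{lin} with
\begin{align*}
F_1&=-v\cdot\nabla\tilde w-\eps(c-\tilde c)\nabla\tilde y-\cR, & F_3&=-\tilde nv,\\
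F_2&=-v\cdot\nabla\tilde y-\eps(c-\tilde c)\dv\tilde w, & F_4&=\eps(\theta-n)-\eps(\tilde\theta-\tilde n).
\end{align*}
Here $\eps(c-\tilde c)=(c_1+O(\eta))z$ and $F_4=O(\eta)z$. Thus $\|U\|$ is comparable to $\|f-\tilde f\|$, and lemma \ref{lem:lin} applies with $G=(-\cR,0,0)$.
\end{proof}

\subsection{Decay}

\begin{lemma}\label{lem:decay}
Let $f$ be as in lemma \ref{lem:energy}, with $\eta(t):=\|f(t)\|_{W^{m,6}}\leq\eta_0$. Then, with $\tau'=\eps^2t'$,
\begin{equation}\label{decay}
\begin{aligned}
\eta(t)\lesssim{}&(1+\tau)^{-2/3}\big(\|f(0)\|_{W^{m+\ell,6/5}}+\|f(0)\|_{H^s}^2\big)+\eta(t)\|f(t)\|_{H^s}\\
&+\int_0^t(1+\tau-\tau')^{-2/3}\,\eta(t')^2\,\|f(t')\|_{H^{s-1}}\,dt' .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The classical Klein-Gordon estimate (see, e.g., \cite{Br85}) states that, for $\ell$ large,
\[
\|e^{-it\sqrt{1-\Delta}}g\|_{L^6}\lesssim t^{-d/3}\|g\|_{W^{\ell,6/5}} .
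\]
Dilating $x$ by $\eps$ gives the same bound for $e^{-it\Lambda}$ with $\eps^2t$ in place of $t$. For $\tau\leq1$ we use instead the embeddings $W^{\ell,6/5}\subset H^{d/3}\subset L^6$. As $d\geq2$, we get
\begin{equation}\label{disp}
\|e^{-it\Lambda}g\|_{L^6}\lesssim(1+\tau)^{-2/3}\|g\|_{W^{\ell,6/5}} .
\end{equation}

Split $\cN=\cN_2+\cN_3$, where $\cN_3:=i\eps^2\nabla\big(H(n)-\frac12H''(0)n^2\big)$. Put $f^{+}=f$ and $f^{-}=\bar f$. The quadratic part $\cN_2$ is $Q$ applied to a sum of bilinear Fourier multipliers acting on $(f^{\iota_1},f^{\iota_2})$. Their symbols are smooth, and all their derivatives grow at most polynomially, uniformly in $\eps$. Define the real-bilinear operator $B$ by dividing each of these symbols by
\[
i\big(\Lambda(\xi+\zeta)-\iota_1\Lambda(\xi)-\iota_2\Lambda(\zeta)\big).
\]
Then
\begin{equation}\label{nf}
(\partial_t+i\Lambda)\big(f-B(f,f)\big)=\mathcal C:=\cN_3-B(\cN,f)-B(f,\cN).
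\end{equation}
By \eqref{nonres}, the derivatives of the new symbols also grow at most polynomially. After division by large even powers of $\jb\xi$ and $\jb\zeta$, these symbols have kernels bounded in $L^1(\R^{2d})$. Therefore
\begin{equation}\label{bil}
\|B(g_1,g_2)\|_{L^{r}}\lesssim\|g_1\|_{W^{\ell,r_1}}\|g_2\|_{W^{\ell,r_2}},\qquad \frac1{r}=\frac1{r_1}+\frac1{r_2},\quad 1<r<\infty .
\end{equation}
Since $B$ obeys the Leibniz rule, it follows that
\[
\|B(f,f)\|_{W^{m,6}}\lesssim\eta\|f\|_{H^s},\qquad \|B(f,f)\|_{W^{m+\ell,6/5}}\lesssim\|f\|_{H^s}^2 .
\]

When $\mathcal C$ is estimated in $W^{m+\ell,6/5}$ by \eqref{bil}, the three factors $f$ in each term carry at most $m+3\ell+2\leq s-1$ derivatives in total. We place the factor with the most derivatives in $L^2$. The other two carry at most $m$ derivatives each, and we place them in $L^6$. Any further factors coming from $H$ go in $L^\infty$. The inner projection $Q$ in $\cN$ acts on $L^3$ or $L^{3/2}$, where it is bounded. Since $\frac12+\frac16+\frac16=\frac56$,
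\[
\|\mathcal C\|_{W^{m+\ell,6/5}}\lesssim\eta^2\|f\|_{H^{s-1}} .
\]
Duhamel's formula for \eqref{nf} and the estimate \eqref{disp} now give \eqref{decay}.
\end{proof}

\section{Global smooth solutions for sub-critical initial data}\label{sec:global}

In the statements of this section, $t$ is the original time of \eqref{EP}, and $N=N(d)$ is the integer in \eqref{indices}.

\subsection{A criterion in every dimension}

\begin{theorem}\label{thm:general}
Let $d\geq2$, let $(u_*,E_*)$ be a sub-critical radial pair with envelope $\Psi$, and let $K>0$. There are $\delta>0$ and $k_0,C<\infty$ with the following property. If $k\geq k_0$ and the curl-free fields $u_0,E_0$ satisfy
\begin{equation}\label{data}
\|(u_0,E_0)\|_{W^{N,6/5}}\leq K,\qquad \|(u_0-u_*,E_0-E_*)\|_{L^2}\leq\delta,
\end{equation}
then \eqref{EP}, with initial velocity $u_0$ and initial density $1+k^{-1/2}\dv E_0$, has a global classical solution. It satisfies
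\begin{equation}\label{rate}
\|(u,E)(t)\|_{W^{2,\infty}}+\sqrt k\,\|\rho(t)-1\|_{W^{1,\infty}}\leq C\big(1+t/\sqrt k\big)^{-2/3},\qquad t\geq0,
\end{equation}
and it is $C^\infty$ if the data belong to every $H^j$. Moreover, uniformly over the data \eqref{data},
\begin{equation}\label{limit}
\sup_{t\geq0}\big\|(E-iu)(t)-e^{-i\sqrt k\,t}\,\Psi(t/\sqrt k)\big\|_{L^\infty}\to0\qquad\text{as }k\to\infty,\ \delta\to0 .
\end{equation}
\end{theorem}

\begin{nota}
No symmetry is required of $(u_0,E_0)$, and $\delta$ is independent of $k$. Each of the three terms of \eqref{NLS} is of order one, so the integral in \eqref{decay} is not small. We control it by the envelope up to a large slow time $T$, and by the decay of the solution afterwards.
\end{nota}

\begin{proof}
We return to the fast time, and write $\eta(t):=\|f(t)\|_{W^{m,6}}$. By lemma \ref{lem:env}, we may enlarge $K\geq1$ so that
\begin{equation}\label{Kenv}
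\|\Psi(\tau)\|_{H^s}+(1+\tau)^{2/3}\|\Psi(\tau)\|_{W^{m,6}}\leq K\qquad\text{for all }\tau\geq0 .
\end{equation}
Below, $C$ depends only on $d$ and $p$. Constants with subscripts may also depend on those subscripts, on $K$ and on the pair $(u_*,E_*)$. We will choose $A$, then $T$, and last $\delta$ and $\eps$.

Since $W^{N,6/5}\subset H^{s+2}$, there is a local $H^{s+1}$ solution. If $K\eps\leq1$, then
\[
\eta(0)+\|f(0)\|_{H^s}+\|f(0)\|^2_{H^s}+\|f(0)\|_{W^{m+\ell,6/5}}\leq CK\eps .
\]
Suppose that on some interval $[0,t_*]$
\begin{equation}\label{boot}
\eta(t)\leq A\eps(1+\tau)^{-2/3}.
\end{equation}
We show that $A$ can be replaced there by $A/2$. All the estimates that follow refer to $[0,t_*]$.

\emph{Step 1: energy.} By \eqref{boot}, $\int\eta^2dt\leq3A^2$. If $A\eps\leq\eta_0$, then \eqref{energy} gives
\begin{equation}\label{top}
\|f(t)\|_{H^s}\leq C_A\eps ,
\end{equation}
with $C_A$ independent of $t_*$ and $T$.

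\emph{Step 2: the range $\tau\leq T$.} Let $\tilde f$ be given by lemma \ref{lem:app}. For small $\eps$, the hypotheses of \eqref{stab} hold with a constant $C_{A,T}\eps$ in the role of $\eta$. The time interval has length at most $T\eps^{-2}$. So the exponential in \eqref{stab} is at most $C_{A,T}$, and $\int\|\cR\|\,dt\leq C_T\eps^2$. Also $f(0)=\eps(\Lambda E_0-iu_0)$ and $\Psi(0)=E_*-iu_*$. Therefore
\[
\|f(t)-\eps e^{-it}\Psi(\tau)\|\leq C_{A,T}\,\eps(\delta+\eps).
\]
Interpolating with \eqref{Kenv} and \eqref{top}, we get
\begin{equation}\label{close}
\|f(t)-\eps e^{-it}\Psi(\tau)\|_{H^{s-1}}\leq C_{A,T}\,\eps(\delta+\eps)^{1/s},\qquad\tau\leq T .
\end{equation}
Recall that $H^{s-1}\subset W^{m,6}$. If $\delta$ and $\eps$ are small in terms of $A$ and $T$, it follows that
\begin{equation}\label{early}
\|f(t)\|_{H^{s-1}}\leq2K\eps,\qquad\eta(t)\leq2K\eps(1+\tau)^{-2/3},\qquad\tau\leq T .
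\end{equation}
These bounds involve neither $A$ nor $T$.

\emph{Step 3: all times.} Splitting the integral at $\tau'=\tau/2$ shows that
\[
\int_{\tau_0}^\tau(1+\tau-\tau')^{-2/3}(1+\tau')^{-4/3}d\tau'\leq C(1+\tau)^{-2/3}(1+\tau_0)^{-1/3},\qquad0\leq\tau_0\leq\tau .
\]
In the integral of \eqref{decay}, where $dt'=\eps^{-2}d\tau'$, use \eqref{early} for $\tau'\leq T$, and use \eqref{boot} and \eqref{top} for $\tau'>T$. The result is
\[
\eta(t)\leq C\eps(1+\tau)^{-2/3}\Big(K^3+AC_A\eps+A^2C_AT^{-1/3}\Big).
\]
Take $A=6CK^3$, with $C$ so large that \eqref{boot} holds strictly at $t=0$. Then choose $T$ with $A^2C_AT^{-1/3}\leq1$. Finally choose $\delta$ and $\eps_0$ so small that steps 1 and 2 apply, and $AC_A\eps\leq1$, for all $\eps\leq\eps_0$. With these choices \eqref{boot} holds with $A/2$.

By continuity, \eqref{boot} and \eqref{top} hold on the whole interval of existence. In particular $\rho$ stays near $1$, and the continuation criterion shows that the solution is global for $k\geq k_0:=\eps_0^{-2}$. Sobolev's inequality turns \eqref{boot} into \eqref{rate}.

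It remains to prove \eqref{limit}. By \eqref{top}, $E-iu=\eps^{-1}f+O(\eps)$ in $L^\infty$. Step 2 gives \eqref{close} with any fixed $T'$ in place of $T$, once $\eps$ is small. For $\tau\geq T'$, both $\eps^{-1}f$ and $\Psi$ are $O\big(A(1+T')^{-2/3}\big)$ in $L^\infty$. Since $T'$ is arbitrary, \eqref{limit} follows.
\end{proof}

\subsection{The planar case: $d=2$}
In two dimensions the criterion is always met.

\begin{theorem}\label{thm:two}
Let $d=2$, and let $u_*,E_*$ be any radial Schwartz vector fields. There is $k_0$ such that, for every $k\geq k_0$, the Euler-Poisson system \eqref{EP} with
\[
u(0)=u_*,\qquad\rho(0)=1+k^{-1/2}\dv E_*
\]
has a global $C^\infty$ solution. More generally, for every $K$ there are $\delta>0$ and $k_0$ such that all curl-free data satisfying \eqref{data} yield global solutions for all $k\geq k_0$. These solutions obey \eqref{rate} and \eqref{limit}.
\end{theorem}

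\begin{proof}
Since $\kappa_2=1/12>0$, a rescaling turns \eqref{NLS} into $i\psi_\tau+\Delta\psi=|\psi|^2\psi$ in $\R^4$. By \cite[Theorem 1.1]{RV07}, every datum in $\dot H^1(\R^4)$ gives a unique global solution of this equation with $\|\psi\|_{L^6(\R\times\R^4)}<\infty$. Schwartz data give Schwartz solutions. Thus \eqref{subcrit} holds for every radial pair, and theorem \ref{thm:general} applies.
\end{proof}

\subsection{Higher dimensions}

\begin{cor}\label{cor:high}
The conclusions of theorem \ref{thm:general} hold in each of the following cases.
\begin{itemize}
\item[(i)] $d=4$, and the radial pair is arbitrary.
\item[(ii)] $d\geq3$ and $E_*-iu_*=e^{i\lambda|x|^2/2}\,x\,g(|x|)$, where $g$ is an arbitrary even Schwartz function and $\lambda\geq\lambda_0(g)$.
\end{itemize}
In particular, in $\R^3$ there are global smooth solutions with arbitrarily large Mach number.
\end{cor}

\begin{proof}
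In case (i), $\kappa_4=0$, so \eqref{NLS} is linear and \eqref{subcrit} follows from the dispersive estimate.

In case (ii) we argue as in \cite{CW92}. In $\R^{d+2}$ write
\[
\psi(\tau,x)=(1+\lambda\tau)^{-\frac{d+2}2}\,e^{\frac{i\lambda|x|^2}{2(1+\lambda\tau)}}\,\chi\Big(\frac\tau{1+\lambda\tau},\frac x{1+\lambda\tau}\Big).
\]
Then \eqref{NLS} on $[0,\infty)$ is equivalent to
\[
i\chi_\sigma+\tfrac12\Delta\chi=\kappa_d(1-\lambda\sigma)^{d}|\chi|^2\chi,\qquad\chi(0)=g,\qquad0\leq\sigma<1/\lambda .
\]
The coefficient of the cubic term is bounded independently of $\lambda$. For large $\lambda$, the local theory in $H^{d+2}$ therefore gives a bounded solution on the whole interval. Hence $\|\psi(\tau)\|_{L^\infty}=O\big((1+\lambda\tau)^{-(d+2)/2}\big)$. Together with the conservation of the $L^2$ norm, this implies \eqref{subcrit}.
\end{proof}

\begin{nota}
For $d=3$, \eqref{NLS} is the defocusing cubic equation in $\R^5$, which is energy-supercritical. We do not know whether all its radial Schwartz solutions satisfy \eqref{subcrit}. If they do, theorem \ref{thm:two} holds in $\R^3$ as well. For $d\geq5$ the equation is focusing, and not every pair is sub-critical.
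\end{nota}

\section{Finite time breakdown when the forcing is too weak}\label{sec:break}

The constant $k_0$ of theorem \ref{thm:two} must depend on the data. We show this by a virial argument of the type used in \cite{Si85,GT99}. Here $t$ is the original time.

\begin{theorem}\label{thm:break}
Let $d=2$ and let $p$ be convex. Let $\rho_0\equiv1$, and let $u_0$ be a smooth radial field supported in $|x|\leq R$. Put $t_1:=\pi/(2\sqrt k)$. If
\begin{equation}\label{super}
\int x\cdot u_0\,dx>\frac\pi4\sqrt k\,(R+t_1)^4,
\end{equation}
then the smooth solution of \eqref{EP} breaks down no later than $t_1$.
\end{theorem}

\begin{proof}
Suppose that the solution is smooth on $[0,t_1]$. It is radial, so $E_t=-\sqrt k\rho u$, and $(\rho,u,E)$ solves a local symmetrizable hyperbolic system. By finite speed of propagation, it equals $(1,0,0)$ for $|x|\geq R+t$. In particular $\int(\rho-1)\,dx=0$.

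Let $I(t):=\frac12\int(\rho-1)|x|^2dx$. Then $I(0)=0$, $I'=\int\rho\,x\cdot u\,dx$, and
\[
I''=\int\rho|u|^2dx+2\int\big(p(\rho)-p(1)\big)dx+k\int\rho\mu\,dx,\qquad\mu:=-x\cdot\nabla\varphi .
\]
The pressure term is nonnegative by convexity. With $r=|x|$ we have $\mu_r=r(\rho-1)$, and $\mu$ vanishes at $r=0$ and for large $r$. Hence
\[
\int(\rho-1)\mu\,dx=2\pi\int_0^\infty\mu\mu_r\,dr=0,\qquad\int\mu\,dx=-\pi\int_0^\infty r^2\mu_r\,dr=-I .
\]
Thus $I''+kI\geq0$, which gives $I(t_1)\geq I'(0)/\sqrt k$. On the other hand, since $\rho\geq0$,
\[
I(t_1)=\frac12\int_{|x|\leq R+t_1}(1-\rho)\big((R+t_1)^2-|x|^2\big)dx\leq\frac\pi4(R+t_1)^4 .
\]
This contradicts \eqref{super}.
\end{proof}

\noindent{\bf Example.} Take $d=2$, a $\gamma$-law pressure with $\gamma\geq1$, and
\[
\rho_0\equiv1,\qquad u_0=\lambda\,x\,\chi(|x|),\qquad\lambda>0,
\]
where $\chi\geq0$ is a nonzero, even, smooth function with compact support. By theorem \ref{thm:break}, there is $c_\chi>0$ such that the solution breaks down whenever $1\leq k<c_\chi\lambda^2$. By theorem \ref{thm:two}, the same data yield a global smooth solution for all $k\geq k_0(\lambda)$. Our arguments do not locate the transition between these two ranges.

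\end{document}
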